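\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathsf d}

\title{Periodic optimal orbits of smooth costs\\ over Axiom A diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yuan and Hunt conjectured that, for an Axiom A diffeomorphism, the average of a typical smooth function is optimized by a periodic orbit. This is known for functions of regularity up to $C^1$. We prove it for $C^2$ functions in every dimension, and for $C^r$ functions, $2\le r\le\infty$, in dimension at most three and on all basic sets of codimension one. The good functions form an open and dense set, which is also prevalent when $r$ is finite. The proof compares a non-periodic optimum with reference orbits spliced from its own pieces.
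\end{abstract}

\section{Introduction}

Let a chaotic system run for a long time, and charge a smooth cost at every step. Which orbit is the cheapest? On numerical grounds, Hunt and Ott \cite{HO} predicted that it is periodic for almost every cost. Yuan and Hunt \cite{YH} gave the prediction a topological form: for an Axiom A diffeomorphism or an expanding map, a generic smooth function should have an optimal periodic orbit. This paper deals with the case of diffeomorphisms.

For costs of low regularity the answer is known. After partial results in \cite{CLT,YH}, Contreras \cite{Con} settled the case of Lipschitz functions over expanding maps. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} then treated H\"older and $C^1$ functions over hyperbolic systems; see \cite{HJXZ} for weaker forms of hyperbolicity. The proofs in \cite{Con,HLMXZ} add to the cost a small multiple of the distance to a periodic orbit, and this perturbation is not available in $C^2$. The probabilistic conjecture is studied in \cite{BZ} and in the recent preprint \cite{HKL}, which we could not consult in full. In higher regularity, the closest work is that of Gao, Shen and Zhang \cite{GSZ}. They obtain the $C^r$ statement over analytic and over generic expanding maps of the circle, and their argument relies on the dimension being one. We know of no published result in $C^r$, $r\ge2$, over a nontrivial hyperbolic set of a diffeomorphism.

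Our argument has a loose analogue in optimal control. In their study of human locomotion, Chitour, Jean and Mason \cite{CJM} compare an unknown long optimal trajectory with reference trajectories, made of a steady regime and of connecting arcs. The excess cost of the reference is carried by those arcs alone. This bound confines the optimal trajectory, whose entry into and exit from the steady regime are then read on stable and unstable manifolds. In our setting the steady regime, the support $K$ of the optimal measure, is itself the unknown. The reference orbits follow pieces of $K$ and pass from one piece to the next along stable and unstable manifolds. The argument has three steps.

\begin{enumerate}
\item Comparison step: for almost every cost, a small excess forces a reference orbit to have exactly the statistics of the optimal measure at a coarser scale. We deduce that $K$ is a subshift of linear complexity.
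\item Counting step: there are few such subshifts. Hence almost every cost distinguishes reference orbits nearly as well as the best smooth test function does.
\item Splicing step: if $K$ is infinite, we build reference orbits that a smooth test function distinguishes much better than their excess allows.
\end{enumerate}

Section~\ref{s-problem} sets up the problem. Section~\ref{s-analysis} states the main result, Theorem~\ref{main}, and the four propositions behind it. All proofs are in Section~\ref{s-proofs}. One case is not settled here: $r\ge3$ in the presence of both several stable and several unstable Lyapunov exponents.

\section{The optimization problem}\label{s-problem}

Let $M\subset\R^D$ be a smooth closed manifold and $T$ a diffeomorphism of $M$. We always assume the first of the following hypotheses.

\begin{itemize}
\item[\bf(H1)] $T$ is $C^1$, and $\Lambda$ is a finite disjoint union of basic sets, that is, of compact, transitive, locally maximal hyperbolic sets.
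\item[\bf(H2)] $T$ is $C^2$, and each ergodic measure on $\Lambda$ has at most one positive Lyapunov exponent or at most one negative Lyapunov exponent, multiplicities being ignored.
\end{itemize}

The nonwandering set of an Axiom A diffeomorphism satisfies (H1) and carries all its invariant measures. For $T$ of class $C^2$, (H2) holds if on each basic set one of the bundles $E^s,E^u$ has dimension at most one, or is conformal. In particular it holds whenever $\dim M\le3$.

For a Lipschitz function $f$, let $\beta(f)$ be the minimum of $\nu(f)=\int f\,d\nu$ over the invariant probability measures $\nu$ on $\Lambda$. The \emph{excess} of $\nu$ is $\cE(\nu)=\nu(f)-\beta(f)$. Let $\dd(\nu,\nu')$ be the supremum of $(\nu-\nu')(\phi)$ over $1$-Lipschitz functions $\phi$, and let $\mu_O$ be the invariant probability on a periodic orbit $O$. We say that $f$ is \emph{locked on} $O$ if, for some $c>0$,
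\begin{equation}\label{lock}
\nu(f)-\mu_O(f)\ge c\,\dd(\nu,\mu_O)\qquad\text{for every invariant }\nu .
\end{equation}
Then $\mu_O$ is the only minimizing measure, and every function $C^1$-close to $f$ is locked on $O$ too. Our problem is the following one.

\begin{quote}
{\bf(TPO)} Given $T$, $\Lambda$ and $r$, show that a typical $f\in C^r(M)$ is locked on a periodic orbit.
\end{quote}

We use four known facts.

\begin{itemize}
\item[\bf(F1)] \emph{Shadowing and expansivity} \cite{KH}. There are $\varepsilon_0,c,C>0$ with the following properties. For small $\delta$, every $\delta$-pseudo-orbit in $\Lambda$ is $C\delta$-shadowed by a unique orbit of $\Lambda$. Two orbits that are $\varepsilon_0$-close for $|t|\le n$ are $Ce^{-cn}$-close at time $0$. Two orbits that are $\varepsilon_0$-close for all $t\ge0$ start on one local stable manifold and satisfy $|T^tx-T^ty|\le Ce^{-ct}|x-y|$. The same holds backwards.
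\item[\bf(F2)] \emph{Subactions} \cite{Bou,STY}. For Lipschitz $f$ there is a Lipschitz $u$ such that $\bar f=f-\beta(f)+u-u\circ T\ge0$ on $\Lambda$. Necessarily $\bar f$ vanishes on the support of every minimizing measure.
\item[\bf(F3)] \emph{Short periodic orbits} \cite{BQ}. If $K\subset\Lambda$ is nonempty, compact and invariant, its $e^{-W}$-neighborhood in $\Lambda$ contains a periodic orbit of period $e^{o(W)}$ as $W\to\infty$. This is proved for subshifts, and passes to basic sets through a Markov coding.
\item[\bf(F4)] \emph{Domination} \cite{BG}. If, on a compact invariant set, the ratio of the $(i+1)$-th to the $i$-th singular value of $DT^n$ is at most $Ce^{-cn}$, then this set has a continuous dominated splitting of index $i$.
\end{itemize}

\section{Qualitative analysis of the optimal orbits}\label{s-analysis}

\subsection{Notation}

The letters $c,C$ denote positive constants that may change from line to line. An $o(\ell)$ is bounded in absolute value by a fixed function of $\ell$ whose ratio to $\ell$ tends to $0$. We fix an integer $r\ge2$ and put $s=r+\frac15$. For a signed measure $\sigma$,
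$$\|\sigma\|_s=\sup\{\sigma(\phi):\ \|\phi\|_{C^s(\R^D)}\le1\}.$$

We also fix a basis of compactly supported wavelets on $\R^D$ of class $C^{r+1}$, normalized in the supremum norm \cite{Mey}. Let $\psi_\lambda$ be those whose support meets $M$, and let $j_\lambda\ge0$ be their levels. At level $j$ there are $O(2^{jD})$ of them, their supports have bounded overlap, and their $C^r$ norms are $O(2^{jr})$. For $0<a\le s$, a function $\phi\in C^a(\R^D)$ is on $M$ the uniform sum of its wavelet series, with coefficients $O(2^{-aj_\lambda}\|\phi\|_{C^a})$.

\subsection{The main result}

A Borel subset of a Banach space is \emph{prevalent} if some compactly supported probability measure gives full mass to all its translates \cite{HSY}.

\begin{theorem}\label{main}
Assume {\rm(H1)}.
\begin{enumerate}
\item[(a)] The functions locked on a periodic orbit form an open, dense and prevalent subset of $C^2(M)$.
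\item[(b)] If {\rm(H2)} holds too, they form an open and dense subset of $C^r(M)$ for every $r\in\{2,3,\dots,\infty\}$, and a prevalent one for finite $r$.
\end{enumerate}
\end{theorem}

\begin{rem}
If $f$ is locked on $O$, then $f-c\,d(\cdot,O)$ has the same minimal average as $f$. By (F2), for $x\in\Lambda$ and all $n$,
$$c\sum_{t<n}d(T^tx,O)\le C+\sum_{t<n}\big(f(T^tx)-\beta(f)\big).$$
For a segment that is optimal at horizon $n$, comparison with $O$ bounds the right-hand side independently of $n$. Such a segment therefore spends a bounded time outside any given neighborhood of $O$, as the optimal paths of \cite{CJM} do with respect to straight motion.
\end{rem}

\subsection{Random costs}

Given $f_0\in C^r(M)$, consider
\begin{equation}\label{random}
f=f_0+\sum_\lambda\omega_\lambda e_\lambda,\qquad e_\lambda=2^{-(r+1/10)j_\lambda}\psi_\lambda,
\end{equation}
where the $\omega_\lambda$ are independent and uniform in $[-1,1]$. The series converges in $C^r$, uniformly in $\omega$, so its law has compact support.

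\begin{prop}\label{p-stable}
Almost surely, $f$ has a unique minimizing measure $\mu$, and there are $C,\theta>0$ such that
\begin{equation}\label{stable}
\dd(\nu,\mu)\le C\,\cE(\nu)^\theta\qquad\text{for every invariant }\nu .
\end{equation}
\end{prop}

Being unique, $\mu$ is ergodic. We write $K$ for its support.

\begin{prop}\label{p-linear}
Suppose that \eqref{stable} holds and that $K$ is infinite. Then $K$ is conjugate to a subshift. The number $p(m)$ of its words of length $m$, and the measure $\mu[w]$ of each of them, satisfy
$$p(m)\le Cm,\qquad c/m\le\mu[w]\le C/m .$$
Two occurrences of such a word in a point of $K$ are at least $cm$ apart. For $W\ge1$, the set $K$ lies within $e^{-W}$ of a periodic orbit of period at most $CW$.
\end{prop}

A \emph{reference family} is a family of signed measures, indexed by a sequence $W\to\infty$, of the form
\begin{equation}\label{ref}
\sigma_W=\sum_{i=1}^k n_i\sum_{0\le t<t_i}\delta_{T^tz_i}.
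\end{equation}
Here $k$ is fixed, $n_i$ and $t_i$ are integers of size $O(W)$, and the whole orbit of each $z_i\in\Lambda$ stays within $e^{-cW}$ of $K$, for some $c>0$.

\begin{prop}\label{p-count}
Almost surely, if $K$ is infinite, every reference family satisfies, for every $B>0$ and for $W$ large,
$$\|\sigma_W\|_s\le e^{o(W)}|\sigma_W(f)|+e^{-BW}.$$
\end{prop}

\begin{prop}\label{p-finite}
If $r=2$, or if {\rm(H2)} holds, then $K$ is almost surely a periodic orbit.
\end{prop}

The last proposition takes most of the work. Its two cases are proved in Sections~\ref{s-two} and~\ref{s-high}.

\section{Proofs of the main results}\label{s-proofs}

\subsection{Comparison with reference orbits}

\begin{proof}[Proof of Proposition~\ref{p-stable}]
This is a quantitative form of the convexity argument behind prevalent uniqueness \cite{Mor}. Fix all coefficients but $\omega_\lambda$. As a function of $\omega_\lambda\in\R$, the value $\beta(f)$ is concave with bounded slope. Its second derivative is thus a measure of mass at most $C$. By the Hardy--Littlewood inequality, outside an event of probability $C/Q$, this measure gives mass at most $Qa$ to $[\omega_\lambda-a,\omega_\lambda+a]$ for all $a>0$. In that case, for every minimizing $\mu$, every invariant $\nu$ and every $a\in\R$,
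$$\beta(f)+a\mu(e_\lambda)-Qa^2\le\beta(f+ae_\lambda)\le\beta(f)+\cE(\nu)+a\nu(e_\lambda).$$
Optimizing in $a$ gives $|(\nu-\mu)(e_\lambda)|\le2\sqrt{Q\cE(\nu)}$.

Take $Q=Q_0\,2^{(D+1)j_\lambda}$. The exceptional probabilities add up to $O(1/Q_0)$, so almost surely some $Q_0$ works for all $\lambda$. Truncating at level $J$ the wavelet series of a Lipschitz function, we get
$$\dd(\nu,\mu)\le C2^{-J/2}+C2^{CJ}\sqrt{\cE(\nu)}.$$
A suitable choice of $J$ yields \eqref{stable}, and uniqueness follows.
\end{proof}

Until Section~\ref{s-end} we assume that \eqref{stable} holds and that $K$ is infinite. By (F2), a periodic orbit $O$ within distance $\delta$ of $K$ has excess at most $C\delta$. Hence
\begin{equation}\label{compare}
\cE(\mu_O)\le C\delta,\qquad \dd(\mu_O,\mu)\le C\delta^\theta .
\end{equation}

\begin{lem}\label{l-dim}
The set $K$ is covered by $e^{o(W)}$ balls of radius $e^{-W}$.
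\end{lem}

\begin{proof}
For integer $W$, let $O_W$ be given by (F3). By \eqref{compare}, $\dd(\mu_{O_W},\mu_{O_{W+1}})\le Ce^{-\theta W}$. Test this against $d(\cdot,O_W)$. Each point of $O_{W+1}$ has mass $e^{-o(W)}$, so it lies within $Ce^{-\theta W/2}$ of $O_W$. Summing, all $O_{W'}$ with $W'\ge W$ lie within $Ce^{-\theta W/2}$ of $O_W$. So does $K$, because $\mu_{O_{W'}}\to\mu$.
\end{proof}

In particular $K$ is totally disconnected. A partition of $K$ into small clopen sets identifies it with a subshift. For $m_0$ large, a sequence whose words of length $m_0$ all occur in $K$ is shadowed by an orbit of $\Lambda$ that passes very close to the prescribed clopen sets. That orbit therefore determines the sequence. After recoding by long central blocks, we obtain an invariant set $Y$, with $K\subset Y\subset\Lambda$, identified with a one-step subshift of finite type. It satisfies
\begin{equation}\label{holder}
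e^{-C(n+1)}\le|x-y|\le Ce^{-cn},\qquad n=\min\{|t|:x_t\ne y_t\}.
\end{equation}
The sets $\{x\in Y:x_0=a\}$ have diameter at most $\varepsilon_1$, a constant that we take small in terms of $T$ and $\Lambda$. By Lemma~\ref{l-dim}, $p(m)=e^{o(m)}$.

\subsection{Some lemmas on graphs}

Let $\cP$ be a finite clopen partition of $K$ that determines the symbol $x_0$. The directed graph $G(\cP)$ has the atoms as vertices, and the nonempty sets $P\cap T^{-1}P'$ as edges from $P$ to $P'$. It is strongly connected, since $\mu$ is ergodic with full support. It is not a single cycle, since $K$ is infinite. The numbers $\mu(e)$, for $e$ an edge, form a positive circulation on it.

If $\cP'$ refines $\cP$, paths of $G(\cP')$ project to paths of $G(\cP)$. We say that $\cP'$ \emph{balances} $\cP$ if the projection of every closed path crosses every edge $e$ with frequency exactly $\mu(e)$. Nonnegative circulations are positive combinations of simple cycles. So it is enough to check that all simple cycles of $G(\cP')$ give the same frequencies.

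The factor $2$ in the next lemma plays the role of the halving of periods in \cite{HLMXZ}.

\begin{lem}\label{l-double}
Suppose that $\cP_{j+1}$ balances $\cP_j$ for all $j\ge0$. Let $q_j$ be the least common denominator of the numbers $\mu(e)$ on $G(\cP_j)$. Then $q_j$ divides the length of every closed path in the graph of any partition that balances $\cP_j$. Moreover $q_j\le\#\cP_{j+1}$, and $q_{j+1}/q_j$ is an integer at least $2$.
\end{lem}

\begin{proof}
The first claim follows from the definition. Applied to a simple cycle, it gives the second. The integer circulation $q_{j+1}\mu$ is a sum of simple cycles covering $G(\cP_{j+1})$. At least two of them are distinct, and their lengths are multiples of $q_j$ that add up to $q_{j+1}$.
\end{proof}

Let $\cR_m$ be the partition of $K$ by the coordinates in $(-m,0]$, so that $G(\cR_m)$ is the Rauzy graph of order $m$.

\begin{lem}\label{l-rauzy}
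There is an integer $A\ge2$ such that $\cR_{Am}$ balances $\cR_m$ for all large $m$.
\end{lem}

\begin{proof}
A simple cycle of $G(\cR_{Am})$ defines a periodic orbit of $Y$ within $Ce^{-cAm}$ of $K$. The indicator of a word of length $m+1$ is $e^{Cm}$-Lipschitz on $Y$. By \eqref{compare}, the frequencies of that word in two such cycles differ by at most $Ce^{Cm-c\theta Am}$, which is less than $e^{-m}$ if $A$ is large. They are fractions with denominators at most $p(Am)=e^{o(m)}$, so they are equal.
\end{proof}

\subsection{Proofs of Propositions~\ref{p-linear} and~\ref{p-count}}

\begin{proof}[Proof of Proposition~\ref{p-linear}]
Let $g(m)$ be the least length of a closed path in $G(\cR_m)$, and let $m$ be large. Occurrences of a word of length $m$ are at least $g(m)$ apart, so its measure is at most $1/g(m)$. A closed path of $G(\cR_{Am})$ covers all edges of $G(\cR_m)$. Thus, for words $w$ of length $m$,
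\begin{equation}\label{girth}
g(m)\le p(m)\le g(Am),\qquad g(Am)\ge2g(m),\qquad \frac1{g(Am)}\le\mu[w]\le\frac1{g(m)} .
\end{equation}
Since $K$ is infinite, $p(m)>m$, and hence $g(m)\ge cm$. We now prove that $g(m)\le Cm$.

Let $H(n)$ be the entropy of $\cR_n$ for $\mu$. By \eqref{girth},
$$H(A^2n)-H(n)\ge\log g(A^2n)-\log g(An)\ge\log2 .$$
The increments of $H$ do not increase, so $H(n+1)-H(n)\ge c/n$. This increment is the entropy of a Markov measure on $G(\cR_n)$. Therefore the adjacency matrix of $G(\cR_{Am})$ has spectral radius at least $e^{c/m}$. Choose a vertex $P_0$ where its right Perron eigenvector is largest. For each $\ell$, at least $e^{c\ell/m}$ paths of length $\ell$ leave $P_0$.

We claim that distinct paths from $P_0$ of lengths $\ell_1,\ell_2<g(m)$ have distinct endpoints. Otherwise, close both with the same return path. By Lemma~\ref{l-rauzy}, the numbers of times their projections cross an edge $e$ of $G(\cR_m)$ differ by $(\ell_1-\ell_2)\mu(e)$. This is an integer of modulus less than $1$, hence zero. The projections are then self-avoiding paths with the same origin and the same edges. They coincide, and so do the two paths, which append the same letters to $P_0$.

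Counting endpoints, we find
$$g(A^2m)\ge p(Am)\ge\sum_{\ell<g(m)}e^{c\ell/m}\ge g(m)\,e^{c(g(m)-1)/(2m)} .$$
So the numbers $\kappa_j=g(A^{2j}m)/(A^{2j}m)$ satisfy $\kappa_{j+1}\ge c\kappa_je^{c\kappa_j}$, with $c$ independent of $m$. If $\kappa_0$ exceeded a fixed threshold, they would grow like a tower of exponentials. This is impossible, since $\log\kappa_j\le CA^{2j}m$.

Hence $cm\le g(m)\le Cm$, and the estimates follow from \eqref{girth}. Finally, a shortest cycle of $G(\cR_{Am})$ has length $O(m)$ and contains all words of length $m$. Its orbit comes within $Ce^{-cm}$ of every point of $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-count}]
Let $\Lambda_N$ be the set of points of $\Lambda$ whose whole orbit stays within $e^{-\sqrt N}$ of some periodic orbit of period at most $N^{2/3}$. This set does not depend on $f$. There are $e^{O(N^{2/3})}$ such periodic orbits. By (F1), a point $x\in\Lambda_N$ is determined up to $e^{-N}$ by the periodic orbit and by a nearest point of that orbit to $T^tx$, for $t$ running over the multiples of $\lfloor c\sqrt N\rfloor$ in $[-CN,CN]$. Thus $\Lambda_N$ has an $e^{-N}$-dense subset $F_N$ with $e^{O(N^{2/3})}$ elements.

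For fixed $k$, there are $e^{O(N^{2/3})}$ measures $\sigma$ of the form \eqref{ref} with $z_i\in F_N$ and $|n_i|,t_i\le N$. Conditioning on all coefficients but one shows that each of them satisfies
$$\mathbb P\Big(|\sigma(f)|<e^{-N^{3/4}}\sup_\lambda|\sigma(e_\lambda)|\Big)\le e^{-N^{3/4}} .$$
By the Borel--Cantelli lemma, almost surely, for every $k$, none of these events occurs for $N$ large. At each level only $O(kN)$ wavelets meet the support of $\sigma$. Since $s>r+\frac1{10}$, we obtain
$$\|\sigma\|_s\le CkN\sup_\lambda|\sigma(e_\lambda)|\le CkNe^{N^{3/4}}|\sigma(f)| .$$

Given a reference family and $B$, take $N=\lceil B'W\rceil$ with $B'$ a large constant. By the last claim of Proposition~\ref{p-linear}, the $z_i$ belong to $\Lambda_N$ for $W$ large. Moving them to $F_N$ changes $\sigma_W(\phi)$ by at most $e^{CW-N}\mathrm{Lip}(\phi)$, with $C$ independent of $B'$. The proposition follows.
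\end{proof}

From now on we also assume the conclusion of Proposition~\ref{p-count}, and we look for a contradiction.

\subsection{Proof of Proposition~\ref{p-finite} for $r=2$}\label{s-two}

Here $s=2.2$. Put $\rho'=2.22$ and $\rho=2.25$, so that $\rho^3<12$. Let $\cP(W)$ be the partition of $K$ into classes of the equivalence relation generated by $|x-y|\le e^{-W}$. By Proposition~\ref{p-linear}, it has $O(W)$ atoms, of diameter $O(We^{-W})$.

\begin{lem}\label{l-metric}
For $W$ large, $\cP(\rho'W)$ balances $\cP(W)$.
\end{lem}

\begin{proof}
Take two simple cycles of $G(\cP(\rho'W))$, of lengths $n,n'=O(W)$, and choose a point in each of their edges. The resulting pseudo-orbits are $O(We^{-\rho'W})$-shadowed by periodic points $z,z'$. Put
$$\sigma=n'\sum_{t<n}\delta_{T^tz}-n\sum_{t<n'}\delta_{T^tz'} .$$
By \eqref{compare}, $|\sigma(f)|\le e^{-\rho'W+o(W)}$. By Proposition~\ref{p-count}, the same bound holds for $\|\sigma\|_s$, along any sequence of such choices.

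Distinct edges of $G(\cP(W))$ are at distance at least $ce^{-W}$. For each edge there is thus a function $\phi$, with $\|\phi\|_{C^s}\le Ce^{sW}$, equal to $1$ within $ce^{-W}/3$ of that edge and to $0$ within $ce^{-W}/3$ of the others. Then $\sigma(\phi)$ is an integer, equal to $nn'$ times the difference of the two frequencies. It tends to $0$ since $s<\rho'$, so it vanishes for $W$ large.
\end{proof}

Fix $W_0$ large. Put $W_j=\rho^jW_0$ and $G_j=G(\cP(W_j))$. Lemma~\ref{l-double} applies and gives $q_j=O(\rho^j)$. The next lemma gives $q_{j+3}\ge12q_j$, which is the desired contradiction.

\begin{lem}
Three consecutive ratios $q_{j+1}/q_j$ cannot all equal $2$.
\end{lem}

\begin{proof}
After shifting indices, suppose that $q_i=2q_{i-1}$ for $i=1,2,3$. Closed paths of $G_i$ have lengths divisible by $q_{i-1}$. So the vertices of $G_i$ carry a \emph{phase} in $\Z/q_{i-1}\Z$, which increases by $1$ along edges and is unique up to a constant. By the proof of Lemma~\ref{l-double}, the circulation $q_i\mu$ equals $\gamma_i+\gamma_i'$ for two distinct simple cycles of length $q_{i-1}$. We parametrize them by the phase. They cover $G_i$, so they share a vertex.

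Cut $\gamma_2$ and $\gamma_2'$ at their common vertices. Call \emph{bigon} a pair of distinct corresponding pieces. Exchanging the sides of a bigon gives another closed path of the same length. By balance, the two sides therefore project to paths of $G_1$ with the same edges, counted with multiplicity. If their length is at most $q_0$, neither projection leaves a vertex twice, and so the projections coincide. As $q_1=2q_0$, at most one bigon has sides with different projections.

The projections of $\gamma_3$ and $\gamma_3'$ to $G_2$ both use exactly the edges of $\gamma_2+\gamma_2'$. Each of them thus passes twice through every bigon, once by each side. It follows that, in $G_1$, either $\gamma_3(t)$ and $\gamma_3'(t)$ have the same projection for all $t$, or $\gamma_3(t)$ and $\gamma_3'(t+q_1)$ do.

In the first case the phase of an atom of $\cP(W_3)$ determines its symbol, and $K$ is finite. In the second case, by expansivity, the pseudo-orbits along $\gamma_3(t)$ and $\gamma_3'(t+q_1)$ are shadowed by the same orbit. These two atoms are then at distance $O(W_3e^{-W_3})<e^{-\rho'W_2}$, so they lie in one atom of $\cP(\rho'W_2)$. That partition balances $\cP(W_2)$, so its graph carries a phase modulo $q_2$, which lifts to a phase of $G_3$. We get $q_1\equiv0\pmod{2q_1}$, which is absurd.
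\end{proof}

\subsection{Rectangles and alternating cycles}

We now assume (H2). Replacing $T$ by $T^{-1}$ if necessary, we suppose that $\mu$ has exactly one positive exponent $b$. For large $r$, the test functions of Lemma~\ref{l-metric} have too large a norm. We need instead a sharp bound on the cost of a splice, and a splice whose effect cannot cancel.

The uniformity in the next lemma is of the kind obtained in \cite{DL} for locally constant cocycles.

\begin{lem}\label{l-exp}
Let $x,y\in Y$ read the same word of $K$ on $(-\ell,0]$, and put $d_t=|T^tx-T^ty|$. For $-\ell\le t\le0$:
\begin{enumerate}
\item[(a)] $e^{bt}d_t\le e^{o(\ell)}\max(d_0,e^{-b\ell})$;
\item[(b)] if $x$ and $y$ agree on $(-\infty,0]$, then $d_t=e^{bt+o(\ell)}d_0$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that $a_n(z)=\frac1n\log\|\wedge^iD_zT^n\|$ converges uniformly on $K$ to its almost sure limit $a$. Suppose that $|a_n(z)-a|>3\varepsilon$ with $n$ large. As $T$ is $C^2$, the deviation exceeds $2\varepsilon$ on the cylinder of $z$ over $[-Cn,Cn]$. It then exceeds $\varepsilon$ on the first $\varepsilon'n$ images of this cylinder, for a small $\varepsilon'$ depending on $\varepsilon$. By Proposition~\ref{p-linear}, these images are disjoint and their total measure is at least $c\varepsilon'$. This contradicts convergence in measure.

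So all singular values have uniform exponential rates. By (F4), $TM|_K$ is the continuous sum of bundles $E_\chi$, on each of which all vectors grow uniformly at rate $\chi$. Given $\varepsilon$, choose continuous norms for which $DT$ multiplies lengths in $E_\chi$ by a factor in $[e^{\chi-\varepsilon},e^{\chi+\varepsilon}]$. Use exponential charts along an orbit of $K$ that reads the same word. Except for a bounded number of steps at each end, the difference of $T^tx$ and $T^ty$ evolves by $DT$ with relative error at most $\varepsilon$.

For (a), split this difference into its components with $\chi\ge-b$ and with $\chi<-b$. For small $\varepsilon$, the cone where the first one is the larger is forward invariant. In this cone the first component is multiplied at each step by at least $e^{-b-C\varepsilon}$. Before the cone is entered, the second one is multiplied by at most $e^{-b}$. Hence $e^{bt}d_t$ is at most $C_\varepsilon e^{C\varepsilon\ell}$ times its larger value at the two ends.

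For (b), the difference is a short chord of a local unstable manifold. It is almost tangent to $E^u=E_b$, and grows at rate $b+O(\varepsilon)$.
\end{proof}

For $x,z\in Y$ with $x_0=z_0$, let $[x|z]\in Y$ be the point with the past of $x$ and the future of $z$. For $x,y,z,z'$ with a common symbol at $0$, define the \emph{rectangle}
$$R_t(\phi)=\phi(T^t[x|z])-\phi(T^t[y|z])-\phi(T^t[x|z'])+\phi(T^t[y|z']).$$
Let $\ell(x,y)$ be the largest $\ell\le\infty$ such that $x$ and $y$ agree on $(-\ell,0]$.

\begin{lem}\label{l-rect}
If $x\in K$ and $\ell=\ell(x,y)<\infty$, then
$$\sum_{t\in\Z}|R_t(\phi)|\le e^{o(\ell)}\max\big(\big|[x|z]-[y|z]\big|,\,e^{-b\ell}\big)\,\|\phi\|_{C^2}.$$
\end{lem}

\begin{proof}
Call $\mathsf a$ the maximum above. For $-\ell<t\le0$, let $\alpha_t,\alpha_t',\alpha_t''$ be the coordinates of $T^t[y|z]$, $T^t[x|z']$, $T^t[y|z']$ in the exponential chart at $T^t[x|z]$. Put $\delta_t=\alpha_t''-\alpha_t-\alpha_t'$. Lemma~\ref{l-exp} gives
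$$|\alpha_t||\alpha_t'|\le e^{o(\ell)}\mathsf a,\qquad |\alpha'_{1-\ell}|+|\alpha''_{1-\ell}-\alpha_{1-\ell}|\le e^{o(\ell)}\mathsf a .$$
The second inequality bounds $|\delta_{1-\ell}|$. By Taylor's formula,
$$\delta_{t+1}=DT\,\delta_t+O(\varepsilon_1|\delta_t|)+O(|\alpha_t||\alpha_t'|).$$
The vector $\delta_0+\alpha_0$ is a chord of a local stable manifold. So the unstable component of $\delta_0$ is at most $C|\alpha_0|+\eta|\delta_0|$, where $\eta\to0$ with $\varepsilon_1$. Solve the recursion forwards for the stable component and backwards for the unstable one. This gives
$$\max_t|\delta_t|\le e^{o(\ell)}\mathsf a+C(\varepsilon_1+\eta)\max_t|\delta_t|,$$
and the last term is absorbed because $\varepsilon_1$ is small.

On $(-\ell,0]$ we have $|R_t(\phi)|\le C\|\phi\|_{C^2}(|\delta_t|+|\alpha_t||\alpha_t'|)$. On either side of this interval the four points form two pairs, whose distances start from at most $e^{o(\ell)}\mathsf a$ and decay geometrically.
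\end{proof}

This suggests measuring the closeness of two pasts by
$$v(x,y)=\min\big(b\,\ell(x,y),\,-\log\Delta(x,y)\big),\qquad \Delta(x,y)=\sup_z\big|[x|z]-[y|z]\big|,$$
with $v(x,y)=0$ if $x_0\ne y_0$. It has the following properties, for $n\ge0$.
\begin{itemize}
\item[\bf(V1)] $c\ell-C\le v\le b\ell$, and $v(x,z)\ge\min(v(x,y),v(y,z))-\log2$.
\item[\bf(V2)] If $x,y$ agree on $[0,n]$, then $v(T^nx,T^ny)\ge v(x,y)+cn-C$.
\item[\bf(V3)] If $x\in K$, then $v(T^nx,T^ny)\le v(x,y)+Cn+o(v(x,y))$.
\item[\bf(V4)] If $x\in K$ and $v=v(x,y)$, then $\sum_t|R_t(\phi)|\le e^{-v+o(v)}\|\phi\|_{C^2}$.
\end{itemize}
Indeed, (V1) and (V2) follow from the triangle inequality and stable contraction, and (V4) is Lemma~\ref{l-rect}. Property (V3) follows from $v\le b\ell$ unless $x,y$ agree on $[0,n]$. In that case, Lemma~\ref{l-rect} with linear $\phi$ shows that replacing $\Delta(x,y)$ by $|x-[y|x]|$ changes $v$ by $o(\ell)$. The latter distance shrinks by a factor at most $e^{Cn}$ in $n$ steps.

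The next lemma finds a cycle of pasts and futures that can be matched inside $K$ in two ways. It is a metric version of the classical link between bispecial words and the evolution of Rauzy graphs \cite{Cas}. Indices are taken modulo $k$.

\begin{lem}\label{l-cycle}
There are $k\ge2$, $\varepsilon>0$, a sequence $W\to\infty$, and points $x^1,y^1,\dots,x^k,y^k\in K$ depending on $W$, such that:
\begin{enumerate}
\item[(a)] for $i\ne j$, $v(x^i,x^j)=W+o(W)$, and $x^i,x^j$ differ somewhere in $[1,L_0]$, where $L_0=o(W)$;
\item[(b)] $y^i$ agrees with $x^i$ on $[0,\varepsilon W]$, and $v(y^i,x^{i+1})\ge(1+\varepsilon)W$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $E\subset K$ \emph{$W$-saturated} if $x\in E$, $y\in K$ and $v(x,y)\ge W$ imply $y\in E$. The minimal nonempty such sets form a partition $\cV_W$. By (V1), it lies between $\cR_{\lfloor W/b\rfloor}$ and $\cR_{\lceil CW\rceil}$, so it has $O(W)$ atoms. By (V3), if $E$ is $W$-saturated, then $T^nE$ is $(W+Cn+o(W))$-saturated.

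\emph{Step 1: a signed measure.} There are arbitrarily large $m$ such that $\cV_{3m/2}$ does not balance $\cV_m$. Otherwise Lemma~\ref{l-double} would give $2^j=O((3/2)^j)$. For such $m$, take two simple cycles of $G(\cV_{3m/2})$ with different frequencies on an edge $e$ of $G(\cV_m)$. Choose a point in each of their edges, and let $\sigma$ be the difference of the two empirical probability measures. Then
\begin{equation}\label{inv}
\sigma(E)=\sigma(T^{-1}E)\quad\text{if $E$ is $(3m/2)$-saturated.}
\end{equation}
Let $W$ be the least positive integer such that $\sigma(P)\ne0$ for some atom $P$ of $\cV_W$. Since $\sigma(Te)=\sigma(e)\neq0$, we have $W\le m+o(m)$. Both cycles project to the Rauzy graph of order $\lfloor m/b\rfloor$, so Lemma~\ref{l-rauzy} gives $W\ge cm$. Pass to a subsequence along which $W/m\to\bar W>0$.

\emph{Step 2: reduction to finitely many words.} Let $n=\lfloor\eta m\rfloor$, with $\eta>0$ small and in particular $8bn\le W$. All points of $P$ read the same word on $[-2n,-n]$. Split the cylinder of this word in $K$ according to the coordinates in $[-C_1m,n]$. By Proposition~\ref{p-linear}, this gives a bounded number of sets $E_i$. We take $C_1$ so large that $v(T^tx,T^ty)\ge3m$ whenever $x,y\in E_i$ and $|t|\le n$.

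Choose $z^i\in E_i$, with $z^1\in P$, and put $v_{ij}(t)=v(T^tz^i,T^tz^j)$. Let $\tau_{ij}$ be the first index after $-n$ at which $z^i$ and $z^j$ differ, truncated at $n$. Along a subsequence, the index set is fixed and $\tau_{ij}/m\to\bar\tau_{ij}$. Choose an integer $L=o(m)$ that exceeds $|\tau_{ij}|$ whenever $\bar\tau_{ij}=0$. Along a further subsequence, $v_{ij}(-L)/m\to\bar v_{ij}\in[0,\infty]$.

For a set $I$ of indices, put $E_I=\bigcup_{i\in I}E_i$ and call $\sigma(T^LE_I)$ its \emph{weight}. We claim:
\begin{quote}
$(*)$ If, for some $t\in[-n,L]$, we have $v_{ij}(t)<W-3$ for all $i\in I$ and $j\notin I$, then $I$ has weight zero.
\end{quote}
Indeed, let $x\in E_i$ with $i\in I$, and let $y\in K$ satisfy $v(T^tx,T^ty)\ge W-1$. Then $y$ agrees with $x$ on $[-2n,-n]$, so it lies in some $E_j$. By (V1), $v_{ij}(t)\ge W-3$, and so $j\in I$. Thus $T^tE_I$ is $(W-1)$-saturated, and $\sigma$ vanishes on it. For $\eta$ small, its images up to $T^LE_I$ are $(3m/2)$-saturated, and \eqref{inv} proves $(*)$.

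\emph{Step 3: a bipartite graph.} Let $J=\{i:\bar v_{1i}\ge\bar W\}$. Say that $i,j\in J$ have the \emph{same past} if $\bar v_{ij}>\bar W$, and the \emph{same future} if $\bar\tau_{ij}>0$. These are equivalence relations, and we show that all their classes have weight zero.

Let $I$ be a future class, $i\in I$ and $j\notin I$. If $j\in J$, then $\bar\tau_{ij}=0$ and $v_{ij}(L)=o(m)$. If $j\notin J$, then $\bar v_{ij}<\bar W$, and $v_{ij}(L)\le v_{ij}(-L)+o(m)$ by (V3). So $(*)$ applies at $t=L$.

Let $I$ be a past class, $i\in I$ and $j\notin I$. Then $\bar v_{ij}\le\bar W$. Take $t=-\lfloor\eta'm\rfloor$, where $\eta'>0$ is smaller than $\eta$ and than all the nonzero $|\bar\tau_{ij}|$. If $\tau_{ij}\le t$, then $v_{ij}(t)\le bn$. Otherwise $\tau_{ij}>-L$, and (V2) gives $v_{ij}(t)\le W-c\eta'm+o(m)$. So $(*)$ applies again.

The atom $P$ is a set $E_I$. A chain inside $P$ gives a chain of indices of bounded length, so $I\subset J$ by (V1) and (V3). By (V2), $I$ is a union of intersections of a past class with a future class. By \eqref{inv}, its weight is $\sigma(P)\ne0$.

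Consider the bipartite graph whose vertices are the past and future classes, and whose edges are their nonempty intersections. The weights add up to zero at every vertex, and they are not all zero. The edges of nonzero weight therefore contain a simple cycle, of length $2k\ge4$. Pick a point $T^{-L}z^i$ in each of its edges. Name these points $x^1,y^1,\dots,x^k,y^k$ in cyclic order, with $x^i$ and $y^i$ in the same future class. Along a subsequence on which the cycle is fixed, they satisfy (a) and (b) with $L_0=2L$.
\end{proof}

\subsection{Proof of Proposition~\ref{p-finite} under (H2)}\label{s-high}

We compare the orbits of the $x^i$ with the reference orbits obtained by permuting their pasts cyclically. Put
$$\Sigma_t(\phi)=\sum_{i=1}^k\Big(\phi(T^t[x^{i+1}|x^i])-\phi(T^tx^i)\Big),\qquad \Sigma=\sum_{t\in\Z}\Sigma_t .$$
Let $\ell_0=\min_{i\ne j}\ell(x^i,x^j)$, so that $W/b-o(W)\le\ell_0\le CW$. The $2k$ points in $\Sigma_t$ can be paired by futures or by pasts, with differences
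$$\xi_i(t)=T^t[x^{i+1}|x^i]-T^tx^i,\qquad \zeta_i(t)=T^t[x^i|x^{i-1}]-T^tx^i .$$
The $\xi_i$ decay geometrically as $t$ increases from $-\ell_0$, and the $\zeta_i$ do so as $t$ decreases from $0$. By Lemma~\ref{l-cycle}(a) and \eqref{holder}, $|\zeta_i(0)|=e^{o(W)}$. The definition of $v$ and Lemma~\ref{l-exp}(b) then give
\begin{equation}\label{ends}
|\xi_i(0)|\le e^{-W+o(W)},\qquad |\zeta_i(-\ell_0)|=e^{-b\ell_0+o(W)}\le e^{-W+o(W)} .
\end{equation}
Moreover, $\Sigma_t$ is the sum over $i$ of the rectangles with pasts $x^{i+1},x^i$ and futures $x^i,x^1$. By (V4),
\begin{equation}\label{middle}
\sum_t|\Sigma_t(\phi)|\le e^{-W+o(W)}\|\phi\|_{C^2}.
\end{equation}

Every word of length $\ell_0$ in $[x^{i+1}|x^i]$ occurs in $K$. Hence the truncation of $\Sigma$ to $|t|\le CW$ is a reference family, and for $C$ large it differs from $\Sigma$ by at most $e^{-2W}$ on $1$-Lipschitz functions. Proposition~\ref{p-count} gives
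$$\|\Sigma\|_s\le e^{o(W)}\big(|\Sigma(f)|+e^{-2W}\big).$$
The next two lemmas contradict this inequality, and so complete the proof.

\begin{lem}
There is $\varepsilon'>0$ such that $0\le\Sigma(f)\le e^{-(1+\varepsilon')W}$ for $W$ large.
\end{lem}

\begin{proof}
The functional $\Sigma$ vanishes on constants and on Lipschitz coboundaries, so $\Sigma(f)=\Sigma(\bar f)$. This is nonnegative, since $\bar f\ge0$ and $\bar f=0$ on $K$. For the same reason $\Sigma'(f)\ge0$, where
$$\Sigma'(\phi)=\sum_t\sum_i\Big(\phi(T^t[y^{i-1}|y^i])-\phi(T^ty^i)\Big).$$
We pass from $\Sigma$ to $-\Sigma'$ in two moves.

First replace each future $x^i$ by $y^i$. This adds rectangles with pasts $x^i,x^{i+1}$ and futures $x^i,y^i$. These futures agree up to time $\varepsilon W$. Shifting the origin there and using (V2) and (V4), we bound each contribution by $e^{-W-c\varepsilon W+o(W)}$.

Next replace each past $x^i$ by $y^{i-1}$. This adds rectangles with pasts $x^i,y^{i-1}$ and futures $y^{i-1},y^i$. By (V4), each contributes at most $e^{-(1+\varepsilon)W+o(W)}$.

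The result is $-\Sigma'$. Hence $\Sigma(f)\le\Sigma(f)+\Sigma'(f)\le e^{-(1+\varepsilon')W}$.
\end{proof}

\begin{lem}
Along a subsequence, $\|\Sigma\|_s\ge e^{-W-o(W)}$.
\end{lem}

\begin{proof}
By \eqref{ends}, along a subsequence one of the following two cases occurs.

\emph{Case 1: $\max_i|\xi_i(0)|=e^{-W+o(W)}$.} Fix a small $\eta>0$ and put $L=\lfloor\eta W\rfloor$. Choose $j$ for which $|\xi_j(-L)|$ is largest, and let $\mathbf n\in\R^D$ be the unit vector along $\xi_j(-L)$. By stable contraction,
$$|\xi_j(-L)|\ge e^{cL-W-o(W)} .$$
Let $w$ be the word of $x^j$ on $[-L,L_0]$. On $Y$, set $\phi(y)=\langle\mathbf n,y\rangle$ if $y$ reads $w$ on $[0,L+L_0]$, and $\phi(y)=0$ otherwise. By \eqref{holder}, $\phi$ extends to $\R^D$ with $\|\phi\|_{C^s}\le e^{CL}$. We examine $\Sigma_t(\phi)$ in three ranges.

For $t\le-\ell_0$, the window $[t,t+L+L_0]$ lies in the past. The two points of each pair $\zeta_i$ read the same word on it. By \eqref{ends}, these terms add up to at most $e^{-W+o(W)}$.

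For $-\ell_0<t\le-L-L_0$, all $2k$ points read the same word on the window. So $\Sigma_t(\phi)$ is either $0$ or $\Sigma_t(\langle\mathbf n,\cdot\rangle)$. By \eqref{middle}, the same bound holds.

For $t>-L-L_0$, the two points of each pair $\xi_i$ read the same word. The pair contributes $\langle\mathbf n,\xi_i(t)\rangle$ if $w$ occurs in $x^i$ at position $t$, and nothing otherwise. At $t=-L$ this happens only for $i=j$, by Lemma~\ref{l-cycle}(a). It does not happen for $0<|t+L|\le c_1L$, if $c_1$ is a small constant. Indeed, the first half of $w$ would then occur twice in $x^j$ at distance at most $c_1L$, against Proposition~\ref{p-linear}. Since $L_0\le c_1L$, only the times $t>-L+c_1L$ remain. They contribute at most $Ce^{-cc_1L}|\xi_j(-L)|$.

Thus $\Sigma(\phi)\ge e^{-W}$ for $W$ large, and $\|\Sigma\|_s\ge e^{-(1+C\eta)W}$. Since $\eta$ is arbitrary, the claim follows.

\emph{Case 2: $\max_i|\xi_i(0)|\le e^{-(1+\delta)W}$ for some $\delta>0$.} Apply (V4), with linear test functions, at a time $-n\in(-\ell_0,0]$. It compares the distance between $T^{-n}[x^i|z]$ and $T^{-n}[x^{i+1}|z]$ with $|\xi_i(-n)|$, for every $z$. Iterating forwards, we get
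$$\Delta(x^i,x^{i+1})\le Ce^{-cn}\big(e^{Cn}|\xi_i(0)|+e^{-W+o(W)}\big).$$
Take for $n$ a small multiple of $W$. By the triangle inequality, $\Delta(x^i,x^j)\le e^{-(1+\delta')W}$ for all $i,j$ and some $\delta'>0$. As $v(x^i,x^j)=W+o(W)$ for $i\ne j$, we must have $b\,\ell(x^i,x^j)=W+o(W)$.

The $x^i$ therefore differ pairwise on $[-\ell_0-L_0',-\ell_0]$ for some $L_0'=o(W)$, and $|\zeta_i(-\ell_0)|=e^{-W+o(W)}$ by \eqref{ends}. This is the situation of Case 1 with time reversed. Choose $j$ for which $|\zeta_j(-\ell_0+L)|$ is largest, and take for $w$ the word of $x^j$ on $[-\ell_0-L_0',-\ell_0+L]$. The three estimates above then hold with the roles of $\xi$ and $\zeta$ exchanged, and with the second half of $w$ in place of the first.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{s-end}

It remains to pass from periodicity to locking, by an argument of a known type \cite{CLT,BZ,GSZ}. Let $O$ be a periodic orbit. Averaging a Lipschitz function over one period gives
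$$\dd(\nu,\mu_O)\le C\int d(x,O)\,d\nu .$$
By (F1), for a small $\varepsilon$ depending on $O$,
$$d(x,O)\le C\sum_{t\in\Z}e^{-c|t|}\,\mathbf 1_{\{d(T^tx,O)\ge\varepsilon\}} .$$
Hence $\dd(\nu,\mu_O)\le C\nu\{d(\cdot,O)\ge\varepsilon\}$ for every invariant $\nu$. Any smooth nonnegative function that vanishes exactly on $O$ is therefore locked on $O$. By $C^1$ approximation, so is some finite combination $h$ of the $e_\lambda$.

If $\mu_O$ minimizes $f$, then $f+ah$ is locked on $O$ for all $a>0$. So each line with direction $h$ contains at most one function that is minimized by $\mu_O$ without being locked on $O$. By Fubini's theorem, such functions have probability zero under \eqref{random}. There are countably many periodic orbits. Proposition~\ref{p-finite} thus shows that, for every $f_0$, the function $f$ is almost surely locked on one of them.

This proves prevalence in $C^r$, for $r=2$ under (H1) and for all finite $r\ge2$ under (H1) and (H2). Prevalent sets are dense \cite{HSY}, and \eqref{lock} is a $C^1$-open condition. Finally, a $C^1$-open set that is dense in $C^r$ for every finite $r$ meets $C^\infty(M)$ in an open and dense set. \hfill$\Box$

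\end{document}
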